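\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\begin{document}
\title[Conformal dimension of quantum spheres]{The conformal dimension of Liouville quantum gravity spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L10; Secondary 60D05, 60G60, 28A78}

\begin{abstract}
Miller and Tian proved that the Brownian sphere has conformal dimension two, and conjectured the same for the $\gamma$-Liouville quantum gravity sphere for every $\gamma\in(0,2)$. We prove this conjecture. We also show that the conformal dimension is almost surely not attained.
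\end{abstract}

\maketitle

\section{Introduction and statement of results}

The uniformization theorem writes every smooth metric on the sphere as a round metric times a conformal factor. Much of this survives without smoothness. Bonk and Kleiner \cite{BK02} showed that an Ahlfors $2$-regular, linearly locally contractible metric sphere is quasisymmetrically equivalent to the round one, and Geyer and Wildrick \cite{GW18} proved a quantitative version for compact orientable surfaces of any genus.

In this paper we ask what survives when the conformal factor is the exponential of a Gaussian free field. The resulting spheres have no quasisymmetric parametrization by the round sphere, so the question is how close to two their dimension can be brought.

Two metrics $d$ and $d'$ on a set $X$ are \emph{quasisymmetrically equivalent}, with \emph{distortion function} $\eta$, if $\eta$ is a homeomorphism of $[0,\infty)$ and
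\[
\frac{d'(x,y)}{d'(x,z)}\le \eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z\in X$. The \emph{conformal dimension} of $(X,d)$, a notion due to Pansu \cite{Pan89}, is the infimum of the Hausdorff dimensions $\dim_H(X,d')$ over all such $d'$. For a topological surface it is at least two.

For $\gamma\in(0,2)$, the \emph{$\gamma$-Liouville quantum gravity sphere}, or \emph{$\gamma$-LQG sphere}, is a random geodesic metric space homeomorphic to the sphere. The underlying field was introduced in \cite{DMS21,DKRV16}, and the metric was constructed in \cite{DDDF20,GM21a}. Its Hausdorff dimension is a constant $d_\gamma>2$ \cite{GP22}. It is not doubling \cite{Tro21,Hug24}, so none of its quasisymmetric images is Ahlfors regular. For $\gamma=\sqrt{8/3}$ it is the Brownian sphere, the scaling limit of uniform random planar maps \cite{MS21,GM21a}. In that case the conformal dimension was recently determined \cite{MT26}:

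\begin{theorem}[Miller--Tian]\label{thm:MT}
The conformal dimension of the Brownian sphere is almost surely two.
\end{theorem}

Miller and Tian conjectured in the same paper that this holds for the $\gamma$-LQG sphere for all $\gamma\in(0,2)$. We prove their conjecture, and we also decide whether the infimum is a minimum.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2)$, and let $(X,d)$ be a $\gamma$-LQG sphere. Almost surely the following statements hold.
\begin{enumerate}
\item For every $p>2$ there is a metric $d'$, quasisymmetrically equivalent to $d$, with $\dim_H(X,d')\le p$. Its distortion function is deterministic and depends only on $\gamma$ and $p$.
\item Every metric $d'$ that is quasisymmetrically equivalent to $d$ has $\dim_H(X,d')>2$.
\end{enumerate}
Thus the conformal dimension of $(X,d)$ is two and is not attained.
\end{theorem}

The proof does not use Theorem~\ref{thm:MT}. As far as we know, part (2) is new even for the Brownian sphere. The critical value $\gamma=2$ is not covered by our argument.

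Our proof of (1) has a parallel in the scheme of Geyer and Wildrick \cite{GW18}. They measure the size of a metric ball in uniformizing coordinates, derive from local quasisymmetry a Harnack inequality between the sizes of neighboring balls, and conclude global quasisymmetry. An LQG sphere comes with uniformizing coordinates, but the Harnack inequality is false for them. We impose it, by enlarging the sizes scale by scale until it holds. The enlarged sizes define a metric quasisymmetrically equivalent to $d$. The total enlargement at a point is controlled by the number of scales at which the local quasisymmetry inequality fails there. We show that this number has an exponential moment of an order greater than two, which gives (1).

For (2), we show that near every point, at a positive fraction of scales, the surface carries a bubble attached by a thin neck. A quasisymmetric change of metric cannot remove these bubbles, and each one contributes a definite amount of extra area.

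Several ingredients have predecessors. The construction of quasisymmetrically equivalent metrics from weights is due to Carrasco Piaggio \cite{CP13} and, independently, to Keith and Kleiner; it also motivates \cite{MT26}. We give a short version that needs no doubling condition. Counting good scales goes back to the mean porosity of Koskela and Rohde \cite{KR97}, and near-independence of the free field across annuli is a standard tool \cite{GM20}. Our bubbles are two-dimensional analogues of the antennas of Bishop and Tyson \cite{BT01} and Azzam \cite{Azz15}.

\section{Background and preliminary results}

\subsection{Notation}
The Euclidean distance in $\C$ is $|z-w|$, and $B(z,r)$ always denotes a Euclidean disk. The symbols $\diam$ and $\dist$ refer to the metric $d$, and $\diam'$ and $\dist'$ to $d'$. If $d$ is a length metric and $U$ is open, the \emph{internal metric} of $U$ is the infimum of the lengths of paths in $U$. The diameter of $K\subset U$ in this metric is written $\diam(K;U)$. Dyadic squares are closed, and $\ell(S)$ is the Euclidean side length of $S$. The letters $c$ and $C$ stand for positive constants that may change from line to line.

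\subsection{Quasisymmetric mappings}
Let $d'$ be quasisymmetrically equivalent to $d$, with distortion function $\eta$. If $E\subset E^*$ and $0<\diam E\le\diam E^*<\infty$, then by \cite[Proposition~10.8]{Hei01},
\begin{equation}\label{eq:qs}
\frac{1}{2\eta(\diam E^*/\diam E)}\le\frac{\diam' E}{\diam' E^*}\le\eta\left(\frac{2\diam E}{\diam E^*}\right).
\end{equation}
If the space is compact and connected, the identity is H\"older continuous in both directions \cite[Corollary~11.5]{Hei01}.

\subsection{The free field and its metric}
Fix $\gamma\in(0,2)$, and put
\[
Q=\frac2\gamma+\frac\gamma2>2,\qquad \xi=\frac{\gamma}{d_\gamma},\qquad \beta=\xi(Q+2)+1.
\]
Let $h$ be a whole-plane Gaussian free field, with covariance kernel $-\log|z-w|$. We write $h_r(z)$ for its average over $\partial B(z,r)$, and normalize by $h_1(0)=0$. Modulo additive constants, the law of $h$ is invariant under translations and dilations. Expanding the kernel in a Fourier series gives
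\begin{equation}\label{eq:modes}
h(e^{-t+i\vartheta})=B_t+\sum_{n\ge1}n^{-1/2}\bigl(U_n(t)\cos n\vartheta+V_n(t)\sin n\vartheta\bigr).
\end{equation}
Here $B_t=h_{e^{-t}}(0)$ is a two-sided standard Brownian motion, $U_n$ and $V_n$ are stationary Ornstein--Uhlenbeck processes with covariance $e^{-n|t-t'|}$, and all these processes are independent.

We use the following properties of the $\gamma$-LQG metric $D_h$. The first three are among its axioms \cite{GM21a}, and the last two are contained in \cite[Theorems~1.7--1.9]{DFGPS20}.

\begin{theorem}\label{thm:lqg}
Almost surely, $D_h$ is a length metric on $\C$ that induces the usual topology. Moreover:
\begin{enumerate}
\item The internal metric of an open set $U$ is determined by $h|_U$.
\item If $f$ is continuous, the $D_{h+f}$-length of a path is the integral of $e^{\xi f}$ with respect to its $D_h$-length.
\item For $r>0$ and $z\in\C$, we have $D_h(rv+z,rw+z)=r^{\xi Q}D_{h(r\cdot+z)}(v,w)$.
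\item If $K$ is a nondegenerate continuum in an open set $U$, then $\diam(K;U)$ has finite moments of all orders less than $4/(\gamma\xi)$. The distance between two disjoint nondegenerate continua has finite moments of all real orders.
\item On each compact set, $D_h(v,w)\ge c|v-w|^\beta$ for a random $c>0$.
\end{enumerate}
\end{theorem}

Say that a random variable is \emph{supported in} an open set $U$ if it is a function of $h|_U$ modulo additive constants. By (1) and (2), ratios of internal distances in subsets of $U$ are supported in $U$.

\begin{lemma}\label{lem:decouple}
Let $A_1,\dots,A_m$ be concentric open round annuli, and suppose that the inner radius of each $A_i$ is at least $\tau>1$ times the outer radius of $A_{i+1}$. If $F_i\ge0$ is supported in $A_i$, then
\[
\E\prod_{i=1}^m F_i\le\prod_{i=1}^m(\E F_i^q)^{1/q},\qquad q=\frac{\tau+1}{\tau-1}.
\]
\end{lemma}

\begin{proof}
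We may center the annuli at $0$. Let $Z_i$ be the pairing of $h$ with a test function of mean zero supported in $A_i$. In \eqref{eq:modes}, the variables $Z_i$ involve increments of $B$ over disjoint intervals. By the Markov property, linear functionals of $U_n$, or of $V_n$, on two intervals at distance $t$ have correlation at most $e^{-nt}$ in absolute value. Summing over the modes with the Cauchy--Schwarz inequality, we see that the correlation of $Z_i$ and $Z_j$ is at most $\tau^{-|i-j|}$ in absolute value. Hence
\[
\Var\sum_i Z_i\le q\sum_i\Var Z_i .
\]

Chen, Dafnis and Paouris \cite[Theorem~1]{CDP15} proved the following. If the covariance matrix of a centered Gaussian vector $(\mathbf Z_1,\dots,\mathbf Z_m)$ is at most $q$ times its block diagonal part, then $\E\prod f_i(\mathbf Z_i)\le\prod\|f_i(\mathbf Z_i)\|_q$ for all measurable $f_i\ge0$. This proves the lemma when each $F_i$ depends on finitely many pairings. The general case follows by truncation, martingale convergence and Fatou's lemma.
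\end{proof}

\subsection{Quantum spheres and regular scales}\label{sec:transfer}
Embed the $\gamma$-LQG sphere so that its three marked points are $0$, $1$ and $\infty$; see \cite{DKRV16,AHS17} for the field and \cite{DFGPS20,GM21b} for the metric. We use only two standard facts about it.
\begin{itemize}
\item Its metric $d$ is a geodesic metric on $X=\widehat\C$ that induces the usual topology.
\item Let $U$ be a bounded open set whose closure avoids $0$ and $1$. Modulo additive constants, the law of its field on $U$ is absolutely continuous with respect to that of $h|_U$.
\end{itemize}
Near a compact subset of $U$, a length metric agrees with the internal metric of $U$ on all sufficiently close pairs of points. Therefore an almost sure statement about $D_h$ \emph{transfers} to $d$, provided that it concerns only sufficiently small scales near a compact subset of $\C\setminus\{0,1\}$ and is unaffected by multiplying the metric by a constant. Theorem~\ref{thm:lqg}(5) is an example.

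For a length metric $d$ on $\C$ or $\widehat\C$ inducing the usual topology, a point $z\in\C$ and an integer $j$, put
\[
L_j(z)=\sup\{d(z,w):|z-w|\le2^{-j}\},\qquad
l_j(z)=\dist\bigl(\partial B(z,2^{-j-1}),\partial B(z,2^{-j})\bigr).
\]
Every $w\notin B(z,2^{-j})$ has $d(z,w)\ge l_j(z)$, so $l_j(z)\le L_j(z)$. Given $M\ge1$ and $\kappa\in(0,1]$, we call the scale $j$ \emph{regular at $z$} if
\begin{equation}\label{eq:regular}
L_i(z)\le M2^{-\kappa(i-j)}\,l_j(z)\qquad\text{for all } i\ge j .
\end{equation}
This is a local quasisymmetry inequality at one point and one scale. Let $b(z,N)$ be the number of scales in $\{1,\dots,N\}$ that are not regular at $z$.

\section{Finding a metric of small dimension}

The construction consists of two deterministic lemmas. The first turns a system of weights into a metric by imposing a Harnack inequality. The second reads off suitable weights from the conformal coordinate.

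\begin{lemma}\label{lem:harnack}
Let $(X,d)$ be a compact geodesic space of diameter one. Let $0<\theta\le1/20$ and $0<\omega\le1/2$, and put $r_n=\theta^n$ and $\Lambda=2\log(1/\omega)$. For $n\ge0$, let $\sigma_n\colon X\to[\omega,1/2]$ be a function such that
\begin{equation}\label{eq:adm}
\sum_{i<m}\sigma_n(y_i)\ge\frac12
\end{equation}
for every chain $y_0,\dots,y_m$ with $d(y_i,y_{i+1})\le r_{n+1}$ and $d(y_0,y_m)\ge r_n/20$. Put
\[
\sigma_n^*(x)=\sup\{\sigma_n(y):d(x,y)\le\Lambda r_{n+1}\}.
\]
Then there is a metric $d'$, quasisymmetrically equivalent to $d$ with distortion function depending only on $\theta$ and $\omega$, such that
\[
d'(x,y)\le\prod_{n<m}\sigma_n^*(x)\qquad\text{whenever } m\ge 0\text{ and } d(x,y)\le r_m .
\]
\end{lemma}

\begin{proof}
Define $\lambda_0=1$ and
\[
\lambda_{n+1}(x)=\sup_{y\in X}\lambda_n(y)\sigma_n(y)e^{-d(x,y)/r_{n+1}}.
\]
The number $\lambda_n(x)$ will be the new size of the ball of radius $r_n$ about $x$. By construction it satisfies the Harnack inequality
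\begin{equation}\label{eq:harnack}
\lambda_n(y)\le e^{d(x,y)/r_n}\lambda_n(x).
\end{equation}
It follows that $\lambda_{n+1}(x)\le\lambda_n(x)\sup_y\sigma_n(y)e^{-d(x,y)/(2r_{n+1})}$. Points with $d(x,y)>\Lambda r_{n+1}$ contribute at most $\omega$ to this supremum. Hence
\begin{equation}\label{eq:decay}
\omega\lambda_n\le\lambda_{n+1}\le\sigma_n^*\lambda_n\le\lambda_n/2 .
\end{equation}
Let $d_n$ be the length metric with density $\lambda_n/r_n$ with respect to $d$-length.

\begin{claim}\label{cl:step}
For all $x,y\in X$, we have $d_n(x,y)\le d_{n+1}(x,y)+\lambda_n(y)/8$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:step}]
Integrating \eqref{eq:harnack} along a geodesic gives
\begin{equation}\label{eq:short}
d_n(v,w)\le\tfrac1{10}e^{1/10}\lambda_n(v)\le\lambda_n(v)/8\qquad\text{if } d(v,w)\le r_n/10 .
\end{equation}
Take a rectifiable path from $x$ to $y$. Cut it into consecutive pieces, ending each piece when it first reaches distance $r_n/10$ from its initial point. By \eqref{eq:short}, the endpoints of the final, incomplete piece are at $d_n$-distance at most $\lambda_n(y)/8$. Again by \eqref{eq:short}, it suffices to show that a complete piece starting at $v$ has $d_{n+1}$-length at least $\lambda_n(v)/8$.

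Put $y_0=v$. Let $y_{i+1}$ be the first point of the piece after $y_i$ at distance $r_{n+1}$ from $y_i$, for as long as there is one. The last point $y_m$ satisfies $d(y_0,y_m)\ge r_n/10-r_{n+1}\ge r_n/20$. Between $y_i$ and $y_{i+1}$ we have $\lambda_{n+1}\ge e^{-1}\lambda_n(y_i)\sigma_n(y_i)$. By \eqref{eq:harnack} and \eqref{eq:adm}, the $d_{n+1}$-length of the piece is at least
\[
e^{-1}\sum_{i<m}\lambda_n(y_i)\sigma_n(y_i)\ge\tfrac12e^{-11/10}\lambda_n(v)\ge\lambda_n(v)/8.\qedhere
\]
\end{proof}

Let $\mathcal F$ be the class of functions $u\colon X\to\R$ such that $|u(z)-u(w)|\le\lambda_m(z)$ whenever $m\ge0$ and $d(z,w)\le r_m$. Define
\[
d'(x,y)=\sup_{u\in\mathcal F}|u(x)-u(y)| .
\]
This is a pseudometric, and $d'(x,y)\le\lambda_m(x)$ if $d(x,y)\le r_m$. Together with \eqref{eq:decay}, this gives the upper bound in the lemma.

\begin{claim}\label{cl:lower}
If $d(x,y)\ge r_n$, then $d'(x,y)\ge\lambda_n(x)/12$.
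\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:lower}]
Put $u_n=d_n(x,\cdot)$, and for $m\ge n$ put
\[
u_{m+1}(z)=\inf_{w\in X}\bigl(u_m(w)+\lambda_m(w)/8+d_{m+1}(z,w)\bigr).
\]
Each $u_m$ is $1$-Lipschitz for $d_m$. Claim~\ref{cl:step} therefore gives $u_m\le u_{m+1}$, and the choice $w=z$ gives $u_{m+1}\le u_m+\lambda_m/8$. By \eqref{eq:decay}, the limit $u$ satisfies $u_m\le u\le u_m+\lambda_m/4$ for all $m\ge n$. In particular $u(x)\le\lambda_n(x)/4$. If $d(x,z)\ge r_n$, then \eqref{eq:harnack} gives
\[
u(z)\ge d_n(x,z)\ge(1-e^{-1})\lambda_n(x)\ge\lambda_n(x)/2 .
\]
So it suffices to show that $v/3\in\mathcal F$, where $v=\min\{u,\lambda_n(x)/2\}$.

Let $d(z,w)\le r_m$. If $m\ge n$, then
\[
|v(z)-v(w)|\le d_m(z,w)+\tfrac e4\lambda_m(z)\le\bigl(e-1+\tfrac e4\bigr)\lambda_m(z)\le3\lambda_m(z).
\]
If $m<n$ and $v(z)\ne v(w)$, then $z$ or $w$ is within distance $r_n$ of $x$. Thus $d(x,z)\le2r_m$, and
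\[
|v(z)-v(w)|\le\lambda_n(x)/2\le\lambda_m(x)/4\le e^2\lambda_m(z)/4\le3\lambda_m(z).\qedhere
\]
\end{proof}

We have shown that
\[
\omega\lambda_n(x)/12\le d'(x,y)\le\lambda_n(x)\qquad\text{if } r_{n+1}<d(x,y)\le r_n .
\]
Hence $d'$ is a metric. Since $\omega\le\lambda_{n+1}/\lambda_n\le1/2$, it is quasisymmetrically equivalent to $d$, with $\eta(t)=C\max\{t^{a},t^{1/a}\}$ for constants $a$ and $C$ depending only on $\theta$ and $\omega$.
\end{proof}

\begin{lemma}\label{lem:metric}
Let $d$ be a geodesic metric of diameter one on $\widehat\C$ that induces the usual topology. Given $M$, $\kappa$ and $\eps>0$, there is a metric $d'$, quasisymmetrically equivalent to $d$, such that
\[
\diam'B(z,2^{-N})\le C\,2^{\,b(z,N)-N}L_N(z)^{-\eps}\qquad\text{for all } z\in\C\text{ and } N\ge1.
\]
The constant $C$ and the distortion function depend only on $M$, $\kappa$ and $\eps$.
\end{lemma}

\begin{proof}
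We apply Lemma~\ref{lem:harnack} with $\omega=\theta^{2/\kappa}$, so that $\Lambda=4\kappa^{-1}\log(1/\theta)$. Put
\[
J=1+\kappa^{-1}\log_2\bigl(80M^2(\Lambda+1)\bigr).
\]
Since $J=O(\log\log(1/\theta))$ as $\theta\to0$, we can fix $\theta\le1/20$ such that
\begin{equation}\label{eq:theta}
\theta M(\Lambda+1)\le1,\qquad 1+\kappa^{-1}\log_2(M/\theta)\le\log_2(1/\omega),\qquad 2^{J+3}\le\theta^{-\eps}.
\end{equation}

Let $\varrho(y,w)=\min\{1,|y-w|\}$, where $\infty$ is given distance one from all other points. This is a metric on the set $\widehat\C$. Put
\[
R_n(y)=\sup\{\varrho(y,w):d(y,w)\le r_{n+1}\},\qquad \rho_n(y)=\inf\{\varrho(y,w):d(y,w)\ge r_n/40\}>0,
\]
and let $\sigma_n(y)$ be the point of $[\omega,1/2]$ closest to $R_n(y)/\rho_n(y)$.

To verify \eqref{eq:adm}, take a chain as in Lemma~\ref{lem:harnack}. Each $y_k$ is at $d$-distance at least $r_n/40$ from $y_0$ or from $y_m$. The triangle inequality for $\varrho$ gives $\sum_{i<m}R_n(y_i)\ge\rho_n(y_k)$ for every $k$. Hence $\sum_{i<m}R_n(y_i)/\rho_n(y_i)\ge1$, which implies \eqref{eq:adm}. Let $d'$ be the resulting metric.

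Fix $z$ and $N$, and consider only scales in $\{1,\dots,N\}$ that are regular at $z$. As $d'\le1$, we may assume that there is at least one. Define the \emph{level} of such a scale $j$ to be the integer $n\ge0$ with
\[
(\Lambda+1)r_{n+1}<l_j(z)\le(\Lambda+1)r_n .
\]
Let $I_n$ be the set of regular scales of level $n$ with $L_j(z)\le r_n/80$. Two regular scales $j<j'$ satisfy $2^{\kappa(j'-j)}\le Ml_j(z)/l_{j'}(z)$, by \eqref{eq:regular}. This has two consequences.
\begin{itemize}
\item[(a)] At most $\log_2(1/\omega)$ regular scales have level $n$, by \eqref{eq:theta}.
\item[(b)] At most $J$ of these lie outside $I_n$, since those have $l_j(z)\ge L_j(z)/M>r_n/(80M)$.
\end{itemize}

We claim that
\begin{equation}\label{eq:gain}
\sigma_n^*(z)\le2^{3-\#I_n}.
\end{equation}
We may assume that $\#I_n\ge2$. Let $j<j'$ be the smallest and largest elements of $I_n$, and let $d(y,z)\le\Lambda r_{n+1}$. If $d(y,w)\le r_{n+1}$, then $d(z,w)<l_{j'}(z)$, so $w\in B(z,2^{-j'})$. This applies also to $w=y$, and hence $R_n(y)\le2^{1-j'}$. If $d(y,w)\ge r_n/40$, then
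\[
d(z,w)>r_n/40-l_j(z)\ge r_n/80\ge L_j(z),
\]
so $w\notin B(z,2^{-j})$. Hence $\rho_n(y)\ge2^{-j}-2^{-j'}\ge2^{-j-1}$. Therefore
\[
R_n(y)/\rho_n(y)\le2^{2-(j'-j)}\le2^{3-\#I_n}.
\]
Since $\omega\le2^{-\#I_n}$ by (a), this proves \eqref{eq:gain}.

Finally, let $j^*$ be the largest regular scale, and choose $m\ge0$ with $r_{m+1}<L_{j^*}(z)\le r_m$. Every regular scale $j$ has $l_j(z)\ge L_j(z)/M>r_{m+1}/M$, so its level is at most $m+1$ by \eqref{eq:theta}. From (a) and (b) we get
\[
N-b(z,N)\le\sum_{n<m}(\#I_n+J)+2\log_2(1/\omega).
\]
If $w\in B(z,2^{-N})$, then $d(z,w)\le L_N(z)\le r_m$. Lemma~\ref{lem:harnack} and \eqref{eq:gain} now give
\[
d'(z,w)\le\omega^{-2}\,2^{(J+3)m}\,2^{\,b(z,N)-N}.
\]
By \eqref{eq:theta}, $2^{(J+3)m}\le r_m^{-\eps}\le L_N(z)^{-\eps}$, and the lemma follows.
\end{proof}

\subsection{Counting irregular scales}
The next estimate is where $Q>2$ is used. What matters is that the exponent $p_0$ exceeds the dimension of the plane.

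\begin{proposition}\label{prop:moment}
There are $p_0>2$ and $\kappa\in(0,1]$, depending only on $\gamma$, with the following property. For each $\eps>0$ there is $M\ge1$ such that, for the metric $D_h$,
\[
\E\,2^{\,p_0b(z,N)}\le2^{\eps N}\qquad\text{for all } z\in\C\text{ and } N\ge1 .
\]
\end{proposition}

\begin{proof}
By translation invariance we may take $z=0$, and we omit it from the notation. Put
\[
A_j=\{2^{-j-2}<|w|<2^{-j+1}\},\qquad \Theta_j=\diam\bigl(\{2^{-j-1}\le|w|\le2^{-j}\};A_j\bigr).
\]
Both $l_j$ and $\Theta_j$ are determined by $h|_{A_j}$. We first show that
\begin{equation}\label{eq:two}
\E\,(\Theta_i/l_j)^{2/\xi}\le C\,2^{-(2Q-2)(i-j)}\qquad\text{for } i\ge j .
\end{equation}

Let $\Xi_j=2^{-\xi Qj}e^{\xi h_{2^{-j}}(0)}$. By Theorem~\ref{thm:lqg}, the laws of $\Theta_j/\Xi_j$ and $l_j/\Xi_j$ do not depend on $j$. The first has a finite moment of some order greater than $2/\xi$, because $2<4/\gamma$. The second has finite moments of all real orders, as does $\Xi_{j+1}/\Xi_j$. For $i<j+3$, \eqref{eq:two} follows from H\"older's inequality. For $i\ge j+3$, write
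\[
\frac{\Theta_i}{l_j}=\frac{\Theta_i}{\Xi_{i-1}}\cdot\frac{\Xi_{i-1}}{\Xi_{j+2}}\cdot\frac{\Xi_{j+2}}{l_j}.
\]
The middle factor is a function of the increment of $B$ between the radii $2^{-j-2}$ and $2^{-i+1}$. By \eqref{eq:modes}, it is independent of the pair formed by the outer factors. Its moment of order $2/\xi$ equals $2^{-(2Q-2)(i-j-3)}$. The product of the outer factors has a uniformly bounded moment of that order, by H\"older's inequality. This proves \eqref{eq:two}.

Fix $p_0\in(2,2Q-2)$. Choose an integer $T\ge4$ so large that the exponent $q$ of Lemma~\ref{lem:decouple} for $\tau=2^{T-3}$ satisfies $(2Q-2)/q>p_0$. Put $a=2/(q\xi)$, and choose $\kappa\in(0,1]$ so that
\[
\zeta=(2Q-2)/q-p_0-a\kappa>0 .
\]
We have $L_i\le\sum_{k\ge i}\Theta_k$. Hence, if $j$ is not regular, there is a \emph{witness} $i\ge j$ with
\begin{equation}\label{eq:witness}
\Theta_i/l_j>(1-2^{-\kappa})M2^{-\kappa(i-j)} .
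\end{equation}

Let $j_1$ be the first irregular scale in $\{1,\dots,N\}$, and let $i_1$ be a witness for it. Let $j_2$ be the first irregular scale in $[i_1+T,N]$, with witness $i_2$, and continue for as long as possible. Then $b(0,N)\le\sum_k(i_k-j_k+T)$. By \eqref{eq:witness},
\[
2^{\,p_0b(0,N)}\le\sum\ \prod_k CM^{-a}\,2^{(p_0+a\kappa)(i_k-j_k)}\,(\Theta_{i_k}/l_{j_k})^a .
\]
Here $C$ does not depend on $M$, and the sum runs over all finite sequences of pairs with $1\le j_k\le N$, $j_k\le i_k$ and $i_k+T\le j_{k+1}$, including the empty sequence.

The $k$th factor is supported in the annulus $\{2^{-i_k-2}<|w|<2^{-j_k+1}\}$, and these annuli satisfy the hypothesis of Lemma~\ref{lem:decouple}. Together with \eqref{eq:two}, this gives
\[
\E\,2^{\,p_0b(0,N)}\le\sum\ \prod_kCM^{-a}2^{-\zeta(i_k-j_k)}\le\Bigl(1+CM^{-a}\sum_{n\ge0}2^{-\zeta n}\Bigr)^N .
\]
The right side is at most $2^{\eps N}$ when $M$ is large.
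\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
It suffices to treat a fixed rational $p\in(2,p_0]$. Choose $\eps>0$ with $2+2\eps+p\beta\eps<p$, and let $M$ be given by Proposition~\ref{prop:moment}. Scale $d$ to have diameter one, and let $d'$ be the metric of Lemma~\ref{lem:metric}. Its distortion function depends only on $\gamma$ and $p$.

Let $K\subset\C\setminus\{0,1\}$ be compact, and let $K_1\subset\C\setminus\{0,1\}$ be a compact neighborhood of $K$. The set $Z_N=K_1\cap2^{-N}\Z^2$ has at most $C4^N$ points. By Proposition~\ref{prop:moment}, Markov's inequality and the Borel--Cantelli lemma, the metric $D_h$ almost surely satisfies
\[
\sum_{z\in Z_N}2^{\,pb(z,N)}\le C\,2^{(2+2\eps)N}\qquad\text{for all } N,
\]
with a random constant $C$. Changing the status of the first $j_0$ scales changes $b(z,N)$ by at most $j_0$, so this statement transfers to $d$ as in Section~\ref{sec:transfer}. So does the bound $L_N(z)\ge c\,2^{-\beta N}$ for $z\in K_1$. Therefore
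\[
\sum_{z\in Z_N}\bigl(\diam'B(z,2^{-N})\bigr)^p\le C\,2^{(2+2\eps+p\beta\eps-p)N}\longrightarrow0 .
\]
These disks cover $K$ when $N$ is large, so $\dim_H(K,d')\le p$. The metric $d'$ does not depend on $K$, and countably many such sets cover $X\setminus\{0,1,\infty\}$. Thus $\dim_H(X,d')\le p$.
\end{proof}

\section{Finding extra area}

Identify a dyadic square $V$ with $[0,4]^2$ by a translation and a dilation. The \emph{core} $V_*$ of $V$ is the dyadic square corresponding to $[1,2]^2$. The \emph{height} $H(V)$ is the least of three numbers: the two $d$-distances between opposite sides of $V_*$, and $\dist(V_*,\partial V)$. Given $A\ge1$ and $\eps>0$, we call $V$ an \emph{$(A,\eps)$-bubble} if
\[
\diam V\le AH(V)\qquad\text{and}\qquad\diam\partial V\le\eps H(V).
\]
The curve $\partial V$ is the thin neck by which the bubble is attached.

Given also an integer $k\ge1$, we call a dyadic square $S$ \emph{good} if it properly contains a bubble $V$ with
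\begin{equation}\label{eq:good}
\ell(S)\le2^k\ell(V)\qquad\text{and}\qquad\diam S\le k\diam V .
\end{equation}
Let $S_0=[2,3]\times[0,1]$. For a dyadic square $S\subset S_0$, let $g(S)$ be the number of good squares $S'$ with $S\subsetneq S'\subset S_0$.

\begin{proposition}\label{prop:bubbles}
There is $A\ge1$ with the following property. For each $\eps>0$ there are $k$ and $c>0$ such that, almost surely, the metric of the $\gamma$-LQG sphere satisfies
\begin{equation}\label{eq:density}
g(S)\ge c\log_2(1/\ell(S))-C\qquad\text{for all dyadic squares } S\subset S_0,
\end{equation}
with a random constant $C$.
\end{proposition}

\begin{proof}
The constant $C$ absorbs finitely many scales, so by Section~\ref{sec:transfer} we may work with $D_h$.

We first produce a single bubble. In the coordinates $V=[0,4]^2$, let $\widehat V$ and $W$ be the open $\frac14$-neighborhoods of $V$ and of $\partial V$, and let $V_{**}=[\frac12,\frac52]^2$. Define $H_0(V)\le H(V)$ like $H(V)$, but with $\partial V_{**}$ in place of $\partial V$. It depends only on the lengths of paths in $V_{**}$. Let $\mathcal E(V)$ be the event
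\[
\diam(V;\widehat V)\le AH_0(V)\qquad\text{and}\qquad\diam(\partial V;W)\le\eps H_0(V).
\]
This event is supported in $\widehat V$, its probability does not depend on $V$, and it implies that $V$ is a bubble.

Fix $A$ so that the first inequality has positive probability. Let $\varphi\ge0$ be smooth and compactly supported, equal to $1$ on $W$ and to $0$ near $V_{**}$. For $t>0$, replacing $h$ by $h-t\varphi$ leaves $H_0(V)$ unchanged, does not increase $\diam(V;\widehat V)$, and multiplies $\diam(\partial V;W)$ by $e^{-\xi t}$. So for large $t$, the field $h-t\varphi$ satisfies $\mathcal E(V)$ with positive probability. By the Cameron--Martin theorem, $\PP(\mathcal E(V))>0$ for every $\eps>0$.

In any nonempty open set we can choose dyadic squares $V_1,V_2,\dots$ so that the sets $\widehat V_n$ lie in that set and in concentric annuli satisfying Lemma~\ref{lem:decouple} with $\tau=2$. The probability that the first $n$ events all fail is at most $(1-\PP(\mathcal E(V)))^{n/3}$. Hence almost surely some $\mathcal E(V_n)$ occurs.

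Now let $S\subset S_0$ be a dyadic square of side $2^{-N}$ with center $z$. For $1\le j\le N$, let $S_j\supset S$ be the dyadic square of side $2^{-j}$. Let $\widetilde S_j\subset S_j$ be the dyadic square of side $2^{-j-2}$ at a corner of $S_j$ farthest from $z$. Given $k_0$, let $\mathcal G_j$ be the event that $\mathcal E(V)$ occurs for some dyadic square $V$ with
\[
\widehat V\subset\widetilde S_j,\qquad\ell(V)\ge2^{-j-k_0},\qquad l_{j-1}(z)\le k_0H_0(V).
\]
This event is supported in the annulus $\{2^{-j-2}<|w-z|<2^{-j+2}\}$.

Moreover, $\PP(\mathcal G_j)\to1$ as $k_0\to\infty$, uniformly in $S$ and $j$. To see this, rescale $S_j$ to the unit square. There are only four possibilities for $\widetilde S_j$. Each almost surely contains a set $\widehat V$ for which $\mathcal E(V)$ occurs, and $l_{j-1}(z)$ is bounded by the $D_h$-diameter of a fixed disk.

Fix $\alpha\in(2/p_0,1)$. By Proposition~\ref{prop:moment} and Markov's inequality, we can choose $M$ so that
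\[
\PP\bigl(b(z,N)>\alpha N\bigr)\le2^{-(2+c)N}
\]
for some $c>0$. Let $f(z,N)$ be the number of $j\le N$ for which $\mathcal G_j$ fails, and let $\pi$ be a uniform upper bound for the failure probabilities. If $f(z,N)>(1-\alpha)N/2$, then $\mathcal G_j$ fails on a set of at least $(1-\alpha)N/10$ indices that are congruent modulo $5$. There are at most $2^N$ such sets, and Lemma~\ref{lem:decouple} applies to each with $\tau=2$. So for large $k_0$,
\[
\PP\bigl(f(z,N)>(1-\alpha)N/2\bigr)\le2^N\pi^{(1-\alpha)N/30}\le8^{-N}.
\]
There are $4^N$ choices of $S$. By the Borel--Cantelli lemma, almost surely $b(z,N)+f(z,N)\le(1+\alpha)N/2$ for all of them once $N$ is large.

If $\mathcal G_j$ occurs and the scale $j-1$ is regular at $z$, then
\[
\diam S_j\le2L_{j-1}(z)\le2Ml_{j-1}(z)\le2Mk_0\diam V .
\]
Thus $S_j$ is good for any $k\ge2Mk_0$. It follows that $g(S)\ge(1-\alpha)N/2-2$ for large $N$, which proves \eqref{eq:density}.
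\end{proof}

\subsection{From bubbles to dimension}
The following theorem is deterministic. By Theorem~\ref{thm:lqg}(5) and Proposition~\ref{prop:bubbles}, applied with $\eps=1,\frac12,\frac13,\dots$, the $\gamma$-LQG sphere almost surely satisfies its hypotheses. It therefore completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:gap}
Let $d$ be a geodesic metric on $\widehat\C$ that induces the usual topology and satisfies $d(v,w)\ge c|v-w|^\beta$ on $S_0$. Suppose that there is $A\ge1$ such that for each $\eps>0$, the estimate \eqref{eq:density} holds with some $k$, $c$ and $C$. Then $\dim_H(S_0,d')>2$ for every metric $d'$ that is quasisymmetrically equivalent to $d$.
\end{theorem}

\begin{proof}
\setcounter{claim}{0}
Let $\eta$ be a distortion function for $d'$. For a bubble $V$, let $s(V)$ be the smaller of the two $d'$-distances between opposite sides of $V_*$. By \eqref{eq:qs},
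\begin{equation}\label{eq:s}
\diam'V\le2\eta(A)s(V),\qquad\diam'\partial V\le\eta(2\eps)\diam'V .
\end{equation}
Fix $\eps$ so small that every bubble has $\diam'\partial V\le s(V)/2$, and then fix $k$ so that \eqref{eq:density} holds. We will construct a measure on $S_0$ as the law of the limit point of a random nested sequence of bubbles.

For a bubble $U\subset S_0$, let $F_U\colon\widehat\C\to\R^2$ be the map whose coordinates are the $d'$-distances to the left side and to the bottom side of $U_*$. For any set $E$, the image $F_U(E)$ lies in a square of side $\diam'E$. The first claim is a form of Besicovitch's length-area argument that sees only the boundaries of squares.

\begin{claim}\label{cl:flow}
There are Borel sets $\Omega(S)\subset F_U(S)$, indexed by the dyadic squares $S\subset U_*$, such that
\begin{itemize}
\item $\Omega(U_*)=[0,s(U)]^2$;
\item $\Omega(S)$ is the disjoint union of the sets assigned to the four quarters of $S$;
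\item the Lebesgue measure of $\Omega(S)$ satisfies $|\Omega(S)|\le(\diam'\partial S)^2$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:flow}]
Let $Y(S)$ be the intersection of the images of all continuous maps $S\to\R^2$ that agree with $F_U$ on $\partial S$. It is a compact subset of $F_U(S)$. It lies in the convex hull of $F_U(\partial S)$, so $|Y(S)|\le(\diam'\partial S)^2$. By the Poincar\'e--Miranda theorem, $Y(U_*)\supset[0,s(U)]^2$.

Extensions over the four quarters of $S$ glue to an extension over $S$. Hence $Y(S)$ is covered by the sets $Y(S')$, where $S'$ runs through the quarters of $S$. Starting from $[0,s(U)]^2$, we can therefore partition $\Omega(S)\subset Y(S)$ inductively into four Borel sets $\Omega(S')\subset Y(S')$.
\end{proof}

The \emph{children} of $U$ are the maximal bubbles contained in $U_*$. They have disjoint interiors. A dyadic square $S\subset U_*$ is \emph{free} if it is not contained in a child. If $S$ is free and good, then a bubble as in \eqref{eq:good} lies in a child $V(S)\subsetneq S$, and this child also satisfies \eqref{eq:good}.

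Fix a small $\delta>0$, and select a random child of $U$ as follows. Choose $y$ uniformly in $\Omega(U_*)$, and descend through the squares $S$ with $y\in\Omega(S)$, beginning at $U_*$. On arriving at a child, stop and select it. At each free good square $S$, stop and select $V(S)$ with probability $\delta$, independently of everything else. By \eqref{eq:density}, the descent stops almost surely. Let $P(U,V)$ be the probability that $V$ is selected.

\begin{claim}\label{cl:transition}
If $\delta$ is small enough, depending only on $A$, $k$ and $\eta$, then
\[
P(U,V)\le\frac{s(V)^2}{s(U)^2}(1-\delta)^{g(V)-g(U)} .
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:transition}]
Let $S$ be a free square or a child. The descent reaches $S$ with probability
\[
s(U)^{-2}\,|\Omega(S)|\,(1-\delta)^{g(S)-g(U_*)},
\]
and $g(U_*)\le g(U)+2$. Claim~\ref{cl:flow} and the choice of $\eps$ give $|\Omega(V)|\le s(V)^2/4$. There are at most $k$ squares $S$ with $V(S)=V$, and each has $g(S)\ge g(V)-k$. By \eqref{eq:qs}, \eqref{eq:good} and \eqref{eq:s}, each also has
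\[
|\Omega(S)|\le(\diam'S)^2\le C_1s(V)^2,\qquad C_1=16\,\eta(k)^2\eta(A)^2 .
\]
Adding up the ways of selecting $V$, we obtain the asserted bound multiplied by
\[
\tfrac14(1-\delta)^{-2}+kC_1\delta(1-\delta)^{-k-2}.
\]
This factor is at most one when $\delta$ is small.
\end{proof}

Fix a bubble $U_0\subset S_0$, which exists by \eqref{eq:density}. Repeated independent selection gives a random sequence $U_0\supset U_1\supset\cdots$. It shrinks to a point that lies in the core of every $U_n$. Let $\mu$ be the law of this point. The descendants of $U_0$ form a tree, in which the squares of each generation have disjoint interiors. By Claim~\ref{cl:transition}, every $U$ in this tree satisfies
\begin{equation}\label{eq:visit}
\PP(\text{the sequence visits } U)\le Cs(U)^2(1-\delta)^{g(U)} .
\end{equation}

\begin{claim}\label{cl:frostman}
There is $t>0$ such that $\mu(E)\le C(\diam'E)^2(\diam E)^t$ for every Borel set $E$ with $0<\diam E<H(U_0)$.
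\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:frostman}]
Put $r=\diam E$. We may assume that $E$ meets the core of $U_0$. Consider the bubbles in the tree whose height exceeds $r$ and whose core meets $E$. Since $d$ is geodesic, each of them contains $E$ in its interior. So they are nested and finite in number. Let $U$ be the smallest.

Suppose that the limit point lies in $E$. Then it is interior to $U$, so the sequence visits $U$. The core of the next bubble $V$ meets $E$. By the choice of $U$ we have $H(V)\le r$, and hence $\diam V\le Ar$. The descent that selected $V$ stopped at a square $S\supset V$ with $\diam S\le kAr$. This has two consequences.

First, $S$ lies in the set $E^*$ of points within $d$-distance $kAr$ of $E$. The point $y$ used in this descent therefore belongs to $F_U(E^*)$. By \eqref{eq:qs}, this set lies in a square of side $C\diam'E$. The probability that $y$ falls in that square is at most $C(\diam'E)^2/s(U)^2$.

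Second, $\ell(S)\le Cr^{1/\beta}$. By \eqref{eq:density}, $g(S)\ge g_r$, where $g_r=c\log_2(1/r)-C$. Given $y$, the probability that the descent reaches a square with $g(S)\ge g_r$ is at most $(1-\delta)^{g_r-g(U)-2}$.

Multiplying these two bounds and \eqref{eq:visit} gives $\mu(E)\le C(\diam'E)^2(1-\delta)^{g_r}$, which proves the claim.
\end{proof}

The identity from $(\widehat\C,d')$ to $(\widehat\C,d)$ is H\"older continuous. So Claim~\ref{cl:frostman} gives $t'>0$ such that $\mu(E)\le C(\diam'E)^{2+t'}$ for all Borel sets $E$ of small positive diameter. Since $\mu$ is a probability measure on $S_0$, the mass distribution principle yields $\dim_H(S_0,d')\ge2+t'$.
\end{proof}

\end{document}
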